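\documentclass[reqno,centertags,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\bbR}{{\mathbb{R}}}
\newcommand{\bbZ}{{\mathbb{Z}}}
\newcommand{\bbC}{{\mathbb{C}}}
\newcommand{\bbT}{{\mathbb{T}}}
\newcommand{\calD}{{\mathcal D}}
\newcommand{\calH}{{\mathcal H}}
\newcommand{\lb}{\label}
\newcommand{\f}{\frac}
\newcommand{\veps}{\varepsilon}
\newcommand{\abs}[1]{\lvert#1\rvert}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\supp}{supp}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\title[Summable Perturbations]{Summable Perturbations of Periodic Schr\"odinger Operators: Scattering for Almost Every Coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

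\begin{abstract}
We prove a general result on scattering for almost every coupling constant and apply it to periodic Schr\"odinger operators on $\bbR^d$. If $W$ is bounded and $\int\abs{W}\abs{x}^{1-d}\,dx<\infty$, the absolutely continuous spectrum survives the perturbation $\lambda_1W_++\lambda_2W_-$ for almost every $(\lambda_1,\lambda_2)$. With an extra weight $\abs{x}^\delta$, wave operators exist off a set of couplings of codimension $\delta$, and this is sharp in high dimensions. For every $d\geq2$, there is also a smooth decaying $W\leq0$ so that $-\Delta+\lambda W$ has absolutely continuous spectrum $[0,\infty)$ for almost every $\lambda$ and none for a dense $G_\delta$ of $\lambda>0$.
\end{abstract}

\maketitle

\section{Introduction} \lb{s1}

It has been known since the trace class theorems of Kato and Rosenblum (see \cite{RS3}) that summable perturbations preserve absolutely continuous spectrum in one dimension. Nevai conjectured a quantitative form of this, the Szeg\H{o} condition, which was proven by Killip--Simon \cite{KS}. Hundertmark--Simon \cite{HS} sought the same for finite gap backgrounds and perturbations of either sign, by way of eigenvalue bounds in gaps. Frank--Simon \cite{FS} completed that program; see \cite{CZ} for infinitely many gaps.

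Far less is known for $d\geq2$. There, the condition that reduces to summability for radial functions is
\begin{equation} \lb{1.1}
\int_{\bbR^d}\f{\abs{W(x)}}{(1+\abs{x})^{d-1}}\,dx<\infty
\end{equation}
Simon \cite{Sim00} conjectured that $-\Delta+W$ keeps its absolutely continuous spectrum even if $\abs{W}$ is replaced by $W^2$ in \eqref{1.1}; see the surveys \cite{DKis,DenS}. Becker--Yang \cite{BY} have recently disproved this. For bounded $W$, \eqref{1.1} is a stronger hypothesis, but it gives neither a trace class perturbation nor finite Lieb--Thirring sums. Laptev--Naboko--Safronov \cite{LNS} obtained a Szeg\H{o} condition under additional integrability that controls the eigenvalues. In three dimensions, Denisov--Kupin \cite{DKup} obtained absolutely continuous spectrum for $W\geq0$ that are summable along the paths of a diffusion, and Denisov \cite{Den08,Den11} treated indefinite $W$ for almost every coupling constant; see also Safronov \cite{Saf}. These results concern the free background and rest on analyticity in the energy. We will use analyticity in the coupling constant instead. This allows any periodic background, needs no eigenvalue bounds, and produces wave operators.

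We first fix notation. Let $A$ be selfadjoint on a separable Hilbert space, and let $B_1,\dots,B_\nu\geq0$ be bounded. For $\lambda\in\bbR^\nu$, put
\begin{equation} \lb{1.2}
C_\lambda=A+\sum_{j=1}^\nu\lambda_jB_j \qquad \Omega_\lambda(t)=e^{itC_\lambda}e^{-itA}
\end{equation}
Thus $\nu=1$ describes perturbations of definite sign, and $\nu=2$ describes $B=B_+-B_-$ with one coupling for each part. With $\varphi_t=e^{-itA}\varphi$, let
\begin{equation} \lb{1.3}
m_\varphi(t)=\sum_{j=1}^\nu\langle\varphi_t,B_j\varphi_t\rangle
\end{equation}
We say the wave operator exists if $\Omega_\lambda(t)$ converges strongly as $t\to\infty$. Section~\ref{s2} is devoted to

\begin{theorem} \lb{T1.1}
Suppose $\int_0^\infty\gamma(t)m_\varphi(t)\,dt<\infty$ for a dense set of $\varphi$.
\begin{enumerate}
\item[(a)] If $\gamma=1$, then for a.e.\ $\lambda$, $A$ is unitarily equivalent to the restriction of $C_\lambda$ to a reducing subspace.
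\item[(b)] If $\gamma(t)=\log^2(2+t)$, the wave operator exists for a.e.\ $\lambda$.
\item[(c)] If $\gamma(t)=(1+t)^\delta$ with $0<\delta\leq1$, the wave operator exists for all $\lambda$ outside a set of Hausdorff dimension at most $\nu-\delta$.
\end{enumerate}
\end{theorem}

For $\delta>1$, Cook's method \cite{RS3} gives the wave operator for all $\lambda$. No compactness is assumed in Theorem~\ref{T1.1}. Our main application, proven in Section~\ref{s3}, is

\begin{theorem} \lb{T1.2}
Let $A=-\Delta+V$ on $\bbR^d$, where $V$ is real, bounded, and periodic with respect to some lattice. Let $\gamma$ be one of the three weights above, and let $W$ be real and bounded with
\begin{equation} \lb{1.4}
\int_{\bbR^d}\f{\gamma(\abs{x})\abs{W(x)}}{(1+\abs{x})^{d-1}}\,dx<\infty
\end{equation}
Then the corresponding conclusion of Theorem~\ref{T1.1} holds for $A+\lambda_1W_++\lambda_2W_-$ with $\nu=2$. If $W$ has a definite sign, it holds for $A+\lambda W$ with $\nu=1$. In particular, under \eqref{1.1} and for almost every coupling, the absolutely continuous spectrum contains $\sigma(A)$ with at least its original multiplicity.
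\end{theorem}

Nothing is assumed about the bands or their edges. The next two results show that the exceptional couplings really occur, already for $V=0$. In Section~\ref{s4}, we show that the dimension bound is attained.

\begin{theorem} \lb{T1.3}
Let $0<\delta<1$ and $d\geq3+2/\delta$. There is a bounded $W\leq0$ obeying \eqref{1.4} with $\gamma(t)=(1+t)^\delta$, so that the set of $\lambda$ for which the wave operator for $-\Delta+\lambda W$ and $-\Delta$ does not exist has Hausdorff dimension exactly $1-\delta$.
\end{theorem}

In Sections~\ref{s5} and \ref{s6}, we show that under \eqref{1.1}, measure and category can give opposite answers.

\begin{theorem} \lb{T1.4}
Let $d\geq2$. There is a $W\in C^\infty(\bbR^d)$ with $W\leq0$, which obeys \eqref{1.1} and tends to zero with all its derivatives, so that
\begin{enumerate}
\item[(a)] $\sigma_{\rm ac}(-\Delta+\lambda W)=[0,\infty)$ for a.e.\ $\lambda\in\bbR$;
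\item[(b)] $\sigma_{\rm ac}(-\Delta+\lambda W)=\emptyset$ for a dense $G_\delta$ of $\lambda\in(0,\infty)$.
\end{enumerate}
\end{theorem}

This is an analog, for absolutely continuous spectrum, of the behavior of dense point spectrum under rank one perturbations found by Simon--Wolff \cite{SW}, del Rio--Makarov--Simon \cite{DMS}, and Gordon \cite{Gor}.

We do not prove a Szeg\H{o} condition. We also leave open whether one coupling constant suffices in Theorem~\ref{T1.2} for indefinite $W$, and whether the bound $1-\delta$ is attained in low dimensions.

\section{Abstract Bounds on Averages over the Coupling} \lb{s2}

In this section, we prove Theorem~\ref{T1.1}. As in Lloyd's model \cite{Llo}, an average over Cauchy distributed couplings turns the perturbation into an absorbing one. That can then be estimated in the manner of Kato's smoothness theory \cite{Kato66}. Let $dP(\lambda)=\prod_j\pi^{-1}(1+\lambda_j^2)^{-1}d\lambda_j$. Inner products are linear in the second factor.

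\begin{proposition} \lb{P2.1}
For all $\varphi$ and $t\leq t'$,
\begin{equation} \lb{2.1}
\int\|\Omega_\lambda(t')\varphi-\Omega_\lambda(t)\varphi\|^2\,dP(\lambda)\leq2\int_t^{t'}m_\varphi(\tau)\,d\tau
\end{equation}
\end{proposition}

\begin{proof}
The function $F(z)=\langle\varphi_t,e^{i(t'-t)C_z}\varphi_{t'}\rangle$ is entire on $\bbC^\nu$, and $\abs{F(z)}\leq\|\varphi\|^2$ when all $\Ima z_j\geq0$. The integrand in \eqref{2.1} is $2\|\varphi\|^2-2\Real F(\lambda)$. By Poisson's formula in each variable, the left side of \eqref{2.1} equals $2\|\varphi\|^2-2\Real F(i,\dots,i)$.

Let $G=(\sum_jB_j)^{1/2}$ and $\psi_\tau=e^{-i(\tau-t)(A-iG^2)}\varphi_t$, so that $F(i,\dots,i)=\langle\psi_{t'},\varphi_{t'}\rangle$. We have
\begin{align}
\f{d}{d\tau}\langle\psi_\tau,\varphi_\tau\rangle&=-\langle G\psi_\tau,G\varphi_\tau\rangle \lb{2.2}\\
\f{d}{d\tau}\|\psi_\tau-\varphi_\tau\|^2&=2\Real\langle G\psi_\tau,G\varphi_\tau\rangle-2\|G\psi_\tau\|^2 \lb{2.3}
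\end{align}
Since $\psi_t=\varphi_t$, the integral of \eqref{2.3} over $[t,t']$ is nonnegative. The Schwarz inequality then gives $\int\|G\psi_\tau\|^2\,d\tau\leq\int\|G\varphi_\tau\|^2\,d\tau=\int m_\varphi\,d\tau$. Integrating \eqref{2.2} finishes the proof.
\end{proof}

For $\nu=1$, Poisson's formula at $z=i\veps$ with $\veps\downarrow0$, together with $F'(0)=i\int m_\varphi$, gives an identity:
\[
\int_\bbR\|\Omega_\lambda(t')\varphi-\Omega_\lambda(t)\varphi\|^2\,\f{d\lambda}{\lambda^2}=2\pi\int_t^{t'}m_\varphi(\tau)\,d\tau
\]

\begin{proof}[Proof of Theorem~\ref{T1.1}]
Fix a countable dense set $\calD$ of vectors with $\int\gamma m_\varphi<\infty$. Since $\Omega_\lambda(t)$ is unitary, convergence need only be checked on $\calD$.

(a) Pick $t_n\uparrow\infty$ so that $\int_{t_n}^\infty m_\varphi\leq4^{-n}$ for the first $n$ vectors in $\calD$. By \eqref{2.1}, for a.e.\ $\lambda$, the operators $\Omega_\lambda(t_n)$ converge strongly to an isometry $\Omega_\lambda$. For $\varphi\in\calD$ and $h>0$,
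\[
\|\Omega_\lambda(t+h)\varphi-\Omega_\lambda(t)\varphi\|\leq C\abs{\lambda}\int_t^{t+h}m_\varphi^{1/2}\,d\tau\to0
\]
as $t\to\infty$. Since $\Omega_\lambda(t+h)=e^{ihC_\lambda}\Omega_\lambda(t)e^{-ihA}$, we get $e^{ihC_\lambda}\Omega_\lambda=\Omega_\lambda e^{ihA}$, which proves (a).

(b) Fix $\varphi\in\calD$. For $j\geq1$, let
\[
a_j=\int_{2^j}^{2^{j+1}}m_\varphi\,dt\qquad M_j(\lambda)=\sup_{2^j\leq t\leq2^{j+1}}\|\Omega_\lambda(t)\varphi-\Omega_\lambda(2^j)\varphi\|
\]
We use the Menshov--Rademacher argument. Bisect $[2^j,2^{j+1}]$ $2j$ times. The increment of $\Omega_\lambda(t)\varphi$ from $2^j$ to a point of the resulting grid is a sum of increments over dyadic intervals, at most one from each of the $2j+1$ generations. By the Schwarz inequality and \eqref{2.1}, the square of the supremum over the grid has $P$-integral at most $2(2j+1)^2a_j$. Between neighboring grid points, $\Omega_\lambda(t)\varphi$ moves by at most $C\abs{\lambda}2^{-j}$. Hence, for any ball $\Lambda$,
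\begin{equation} \lb{2.4}
\int_\Lambda M_j(\lambda)^2\,d\lambda\leq C_\Lambda(j^2a_j+4^{-j})
\end{equation}
In case (b), the right side is summable, so $M_j\to0$ a.e. By \eqref{2.1} and Fatou's lemma,
\[
\sum_j\int\|\Omega_\lambda(2^j)\varphi-\Omega_\lambda\varphi\|^2\,dP\leq2\sum_j\int_{2^j}^\infty m_\varphi\,dt<\infty
\]
Thus $\Omega_\lambda(t)\varphi\to\Omega_\lambda\varphi$ for a.e.\ $\lambda$.

(c) Now $a_j\leq C2^{-\delta j}$. The norm in the definition of $M_j$ equals $\|e^{i(t-2^j)C_\lambda}\varphi_t-\varphi_{2^j}\|$, so $M_j$ is Lipschitz with constant $C2^j$. Let $E_j=\{\lambda\in\Lambda:M_j(\lambda)>j^{-2}\}$ and $r_j=cj^{-2}2^{-j}$ with $c$ small. On the $r_j$-neighborhood of $E_j$, we have $M_j>\f12j^{-2}$. By \eqref{2.4} for a larger ball, this neighborhood has measure at most $Cj^62^{-\delta j}$. So $E_j$ is covered by at most $Cj^62^{-\delta j}r_j^{-\nu}$ balls of radius $r_j$. Since $\sum_jj^62^{-\delta j}r_j^{\sigma-\nu}<\infty$ for $\sigma>\nu-\delta$, the set $\limsup E_j$ has dimension at most $\nu-\delta$. At all other points of $\Lambda$, $\sum M_j<\infty$, so $\Omega_\lambda(t)\varphi$ converges. Taking a countable union over $\varphi$ and $\Lambda$ proves (c).
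\end{proof}

\section{Weighted $L^1$ Perturbations of Periodic Schr\"odinger Operators} \lb{s3}

We turn to Theorem~\ref{T1.2}. Let $\Gamma$ be the period lattice and $\Gamma^*$ its dual, so $\Gamma\cdot\Gamma^*\subset2\pi\bbZ$. We use the following facts from Floquet theory; see \cite{Kuch,RS4,Wil}. The operator $A$ is purely absolutely continuous, and is the direct integral of $A(k)=(-i\nabla+k)^2+V$ on $L^2(\bbR^d/\Gamma)$. Each band function has locally constant multiplicity on an open set of full measure. On that set it is real analytic and locally has an analytic orthonormal basis of eigenfunctions. Finally, there is an entire function $D(k,E)$ on $\bbC^{d+1}$, a regularized determinant, which vanishes exactly when $A(k)-E$ is not invertible.

We need to know that Bloch waves spread in all directions.

\begin{lemma} \lb{L3.1}
Let $E(k)$ be a real analytic eigenvalue of $A(k)$ on a ball $O\subset\bbR^d$. Then its Hessian $E''(k)$ is invertible for a.e.\ $k\in O$.
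\end{lemma}

\begin{proof}
If not, $\det E''\equiv0$. After shrinking $O$, the map $\nabla E$ has constant rank less than $d$, and its image is a manifold. Along a fiber of $\nabla E$, the tangent space $\ker E''$ is the normal space to the image at one fixed point, so the fibers are affine. Thus each $k\in O$ lies on a segment on which $E(k+\tau v)=E(k)+c\tau$. As $D$ is entire, $E(k)+c\tau\in\sigma(A(k+\tau v))$ for all real $\tau$. As $A$ is bounded below, $c=0$.

The closure of $\bbR v$ in $\bbR^d/\Gamma^*$ is a subtorus, so it contains a closed line. We may therefore take $v\in\Gamma^*\setminus\{0\}$ and still have
\begin{equation} \lb{3.1}
D(k+\tau v,E(k))=0\qquad\text{for all }\tau\in\bbR
\end{equation}
One $v$ serves for a set of $k$ of positive measure, and so, by analyticity, for all $k\in O$.

Fix $k_0\in O$ and $\xi\in\Gamma$ with $\xi\cdot v\neq0$, and let
\[
Z=\{(z,E)\in\bbC^2:D(k_0+z\xi+\tau v,E)=0\text{ for all }\tau\in\bbR\}
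\]
We adapt the argument of Thomas \cite{Tho}. Let $z=a+ib$ with $b\neq0$, and put $k'=k_0+a\xi+\tau v$. For $p\in\Gamma^*$,
\[
\Ima[(p+k'+ib\xi)^2-E]=2b\,\xi\cdot(p+k')-\Ima E
\]
We can choose $\tau$ so that this has modulus at least $2\pi\abs{b}$ for all $p$. Hence $2\pi\abs{\Ima z}\leq\|V\|_\infty$ on $Z$.

By \eqref{3.1}, the analytic set $Z$ contains the graph of $E(k_0+z\xi)$ near $z=0$. The component containing this graph is a curve in $\bbC^2$, so it is the zero set of an entire function $h$. Pick $E_0$ with $h(\cdot,E_0)\not\equiv0$, and let $\rho(z)$ be the distance from $E_0$ to the zeros of $h(z,\cdot)$. By Hartogs' theorem (see \cite{Hor}), $-\log\rho$ is subharmonic or identically $-\infty$ on the connected dense set $\{z:h(z,E_0)\neq0\}$. It is $-\infty$ for large $\abs{\Ima z}$, and so everywhere. This contradicts the presence of the graph.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1.2}]
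Consider the wave packets
\[
\varphi_t(x)=\int e^{i(k\cdot x-tE(k))}g(k)u(k,x)\,dk
\]
Here $E(k)$ and $u(k,\cdot)$ are an analytic eigenvalue and eigenfunction, and $g\in C_0^\infty$ is supported in a small ball on which $\nabla E\neq0$ and $E''$ is invertible. By Lemma~\ref{L3.1}, such vectors span a dense set. By elliptic regularity, all $k$-derivatives of $u$ are bounded uniformly in $x$.

Stationary phase (see \cite{RS3}) gives $\abs{\varphi_t(x)}\leq C(1+t)^{-d/2}$ for $t\geq0$. If $c$ is small and $t\notin[c\abs{x},\abs{x}/c]$, integration by parts gives $\abs{\varphi_t(x)}\leq C_N(1+t+\abs{x})^{-N}$ for every $N$. Therefore
\begin{equation} \lb{3.2}
\int_0^\infty\gamma(t)\abs{\varphi_t(x)}^2\,dt\leq C\,\f{\gamma(\abs{x})}{(1+\abs{x})^{d-1}}
\end{equation}
Multiplying by $\abs{W(x)}$ and integrating, we get $\int\gamma m_\varphi\,dt<\infty$. This property is preserved under linear combinations, so Theorem~\ref{T1.1} applies.
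\end{proof}

\section{Exceptional Sets of Maximal Dimension} \lb{s4}

The potential in Theorem~\ref{T1.3} consists of thin radial tubes. At one particular coupling, the cross section of a tube has a zero energy eigenfunction. The tube then resonates with outgoing waves of every energy.

\begin{proof}[Proof of Theorem~\ref{T1.3}]
Let $n=d-1$, so $n\geq5$. Pick a smooth positive superharmonic $u$ on $\bbR^n$ equal to $\abs{y}^{2-n}$ for $\abs{y}\geq1$. Then $u\in L^2$, and $w=-\Delta u/u\geq0$ is supported in the unit ball. Let $R_j\to\infty$ very rapidly. Suppressing $j$, put
\[
M=\lfloor R^{1-\delta}j^{-2}\rfloor\qquad a=R^{2/n}\qquad b=aM^{-1/n}\qquad\lambda_i=1+i/M
\]
for $1\leq i\leq M$. Using cosets in a cubic grid in one chart, choose disjoint sets $\Sigma_1,\dots,\Sigma_M\subset S^{d-1}$ so that each is $10a/R$-separated, each has cardinality comparable to $(R/a)^n=R^{n-2}$, and their union is $b/R$-separated. With $y_\omega=x-(x\cdot\omega)\omega$, define
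\[
W(x)=-\sum_j\sum_{i=1}^M\sum_{\omega\in\Sigma_i}\lambda_i^{-1}w(y_\omega)1_{[R,4R]}(x\cdot\omega)
\]
where $\omega^\perp$ is identified with $\bbR^n$. The tubes are disjoint, so $W$ is bounded. Scale $j$ contributes at most $CMR^{n-2}\cdot R\cdot R^{\delta-n}\leq Cj^{-2}$ to \eqref{1.4}.

If $R_j$ grows fast enough, the set $K=\bigcap_j\bigcup_i[\lambda_i-R^{-1},\lambda_i]$ has dimension $1-\delta$; see \cite[Example~4.6]{Fal}. By Theorem~\ref{T1.2}, it suffices to show that the wave operator does not exist for $\lambda\in K$.

Suppose it does, and let $H=-\Delta+\lambda W$. Applying it to a suitable Gaussian, we get a solution $\psi_t=e^{-itH}\psi_0$ with $\|\psi_t-\phi_t\|\to0$, where
\[
\phi_t(x)=t^{-d/2}e^{i\abs{x}^2/4t}e^{-\abs{x}^2/t^2}
\]
At scale $j$, pick $i$ with $\abs{\lambda-\lambda_i}\leq1/R$. Let $0\leq\zeta\in C_0^\infty(1,2)$ be nonzero, and put $g_t(r)=t^{-1/2}e^{ir^2/4t}\zeta(r/t)$. Then $\|(i\partial_t+\partial_r^2)g_t\|=O(t^{-2})$. Let $u_a=u\,\eta(\cdot/a)$, where $\eta\in C_0^\infty(\abs{y}<2)$ is $1$ on the unit ball. Then $f_a=(\Delta+w)u_a$ obeys
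\[
\|f_a\|_2=Ca^{-n/2}=C/R\qquad\|f_a\|_1=C\qquad\int f_a=\int wu>0
\]
For $R\leq t\leq2R$, set
\[
\chi_t=\abs{\Sigma_i}^{-1/2}\sum_{\omega\in\Sigma_i}g_t(x\cdot\omega)u_a(y_\omega)
\]
and define $\rho_t$ in the same way with $f_a$ in place of $u_a$. The summands have disjoint supports, so $\|\chi_t\|=O(1)$, $\|\rho_t\|=O(1/R)$, and
\[
(i\partial_t-H)\chi_t=\rho_t+\rho_t'+O(R^{-2})
\]
in $L^2$. Here $\rho_t'$ is supported in the tubes of scale $j$, and comes from $\lambda\neq\lambda_i$ and from the tubes of the other $\Sigma_{i'}$. Since $2(n-2)>n$ and $b^n\geq R^{1+\delta}$,
\[
\|\rho_t'\|^2\leq CR^{-2}+Cb^{-2(n-2)}\leq CR^{-2}
\]
where the last step uses $\delta(n-2)\geq2$. These tubes have volume $o(R^d)$, so $\langle\psi_t,\rho_t'\rangle=o(1/R)$.

Now $a^2/R\to0$. Hence $\abs{\langle\phi_t,\chi_t\rangle}\leq R^{-d/2}\|\chi_t\|_1\leq Ca^2/R\to0$, and so $\langle\psi_t,\chi_t\rangle=o(1)$. Also $e^{i\abs{y}^2/4t}\to1$ on $\supp f_a$, so
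\[
i\f{d}{dt}\langle\psi_t,\chi_t\rangle=\langle\phi_t,\rho_t\rangle+o(1/R)=c\,\abs{\Sigma_i}^{1/2}t^{-n/2}+o(1/R)
\]
with a fixed $c>0$. The main term is positive and comparable to $1/R$. Integrating over $[R,2R]$ gives a contradiction.
\end{proof}

\section{Concentrating a Wave at Small $L^1$ Cost} \lb{s5}

Far from the origin, an outgoing wave of energy $k^2$ evolves in the angular variable by a time-dependent Schr\"odinger equation, and \eqref{1.1} becomes the space-time $L^1$ norm of the potential. In this section we study that equation,
\begin{equation} \lb{5.1}
i\partial_t\psi=s(-\partial_y^2+Q(t,y))\psi\qquad y\in\bbT=\bbR/\bbZ
\end{equation}
Here $s=1/2k$ runs through $J=[s_1,s_2]\subset(0,\infty)$, to which we give total mass one.

A \emph{control} is a bounded measurable $Q\leq0$ on some $[0,T]\times\bbT$. Its \emph{cost} is $\|Q\|_1$. We write $U_Q(s)$ for the propagator of \eqref{5.1} from $0$ to $T$, and $U_Q$ for the resulting unitary on $\calH=L^2(J\times\bbT)$. We will prove

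\begin{theorem} \lb{T5.1}
For each $\veps>0$, there is a $\kappa>0$ with the following property. If $b\in L^2(\bbT)$ is a unit vector supported in $[0,\kappa]$ and $\Theta:J\to\bbR$ is measurable, there is a control with $\|Q\|_1<\veps$ and $\|U_Q1-e^{i\Theta}b\|_\calH<\veps$.
\end{theorem}

We first show that any phase, depending on both $s$ and $y$, can be imposed on a set at a cost proportional to its measure. Waves that are already concentrated can then be moved almost for free. Next, an intense beam crossing a weak moving well can carry off all of the constant wave it meets. Many such beams can share a small initial set and a small final set, as in Besicovitch's construction. Controlling a continuum of systems at once goes back to Li--Khaneja \cite{LK}, and moving states by phases and short free flights appears in Beauchard--Pozzoli \cite{BP}. Our concern is the cost.

We use four elementary facts. Constants in this section may depend on $J$.
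\begin{enumerate}
\item[(i)] When controls are applied in succession, costs add and errors add. If $\psi$ solves \eqref{5.1} up to a residual $\rho$, then $\|U_Q(s)\psi(0)-\psi(T)\|\leq\int\|\rho\|\,dt$.
\item[(ii)] By cutting off and mollifying, any control is approximated by controls in $C_0^\infty((0,T)\times\bbT)$ of no greater cost. The propagators converge strongly, uniformly in $s$.
\item[(iii)] If $f,g$ are real and $Q$ takes $f$ to within $\veps$ of $e^{i\alpha(s)}g$, then $Q(T-t,y)$ takes $g$ to within $\veps$ of $e^{i\alpha(s)}f$.
\item[(iv)] Let $g_\tau$, $0\leq\tau\leq1$, be a smooth family of real normalized eigenfunctions of $-\partial^2+v_\tau$, with $v_\tau$ smooth and the eigenvalues simple. Then some control takes $g_0$ as close as we like to $e^{is\Lambda}g_1$, uniformly in $s$, for some real $\Lambda$. This is the adiabatic theorem \cite{Kato50} applied to $Q=v_{t/T}-\text{const}$. It also holds within the space of even functions.
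\end{enumerate}
We say $Q$ \emph{realizes} a real $\Theta\in C(J)$ within $\veps$ if $\sup_s\|U_Q(s)1-e^{i\Theta(s)}\|\leq\veps$.

\begin{lemma} \lb{L5.2}
Given $\Theta$ and $\veps$, there is a $K$ so that for every $\Lambda\geq0$, the function $\Theta(s)-\Lambda s$ is realized within $\veps$ at cost at most $K$.
\end{lemma}

\begin{proof}
We work with even functions, that is, with the Neumann problem on $[0,\f12]$. Arbitrarily close to $1$ in $L^2$, there is a smooth even normalized $h$ with exactly one zero in $[0,\f12]$, an interior one, near which $h$ is linear. It is the second eigenfunction for the smooth potential $h''/h$. Deforming this potential to zero and using (iv) and (iii), we can pass from $1$ to $e=\pm\sqrt2\cos2\pi y$ and back, up to a fixed phase linear in $s$. So it suffices to prove the lemma with $e$ in place of $1$.

Let $E=4\pi^2$. Taking $Q=0$ for time $\Lambda/E$ multiplies $e$ by $e^{-i\Lambda s}$ at no cost. So we may take $\Lambda=0$. We may also drop the condition $Q\leq0$, since subtracting a positive constant from $Q$ produces a phase that such waiting undoes.

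The $\Theta$ for which $e$ can be taken arbitrarily close to $e^{i\tau\Theta}e$, for every $\tau>0$, form a closed convex cone in $C(J)$. We must show it is all of $C(J)$. Let $H=-\partial^2-E$, whose eigenvalues are $-E,0,3E,\dots$. Take
\[
Q=-E+2\eta\cos(\omega t)\phi(y)
\]
where $0<2\omega<s_1E$ and $\phi$ is smooth, real, and even with $\phi e\perp e$. Put
\begin{gather*}
a_\pm=-s(sH\pm\omega)^{-1}\phi e\qquad\psi_1=a_+e^{i\omega t}+a_-e^{-i\omega t}\\
\mu(s)=-s\langle\phi e,a_++a_-\rangle
\end{gather*}
The equation $(i\partial_t-sH)\psi_2=\mu e+2s\cos(\omega t)\phi\psi_1$ has a time-periodic solution. Indeed, $sH\pm2\omega$ is invertible, and the time average of the right side is orthogonal to $e$. Then $e^{i\eta^2\mu t}(e+\eta\psi_1+\eta^2\psi_2)$ solves \eqref{5.1} up to $O(\eta^3)$. Taking $T=\tau/\eta^2$ and $\eta\to0$ shows that $\mu$ is in the cone.

Since $e\neq0$ a.e., we can let $\phi e$ tend to a normalized eigenfunction of $H$ with eigenvalue $E'=-E$ or $3E$. Then $\mu\to2s^3E'/(s^2E'^2-\omega^2)$. So the cone contains $\pm s^3/(s^2-x)$ for all small $x>0$. A measure on $J$ annihilating these functions annihilates $s^{1-2n}$ for all $n\geq0$, and so is zero.
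\end{proof}

\begin{lemma} \lb{L5.3}
Let $I_1,\dots,I_p$ be disjoint arcs, let $Q_i$ realize $\Theta_i$ within $\veps$, and put $\Theta=\sum\Theta_i(s)1_{I_i}(y)$. There are controls $P_n$ with $\limsup\|P_n\|_1\leq\sum\abs{I_i}\|Q_i\|_1$ so that for every $f\in L^2(\bbT)$,
\[
\limsup_n\,\sup_s\|U_{P_n}(s)f-e^{i\Theta}f\|\leq2\veps\|f\|
\]
\end{lemma}

\begin{proof}
At the price of doubling $\veps$, we may suppose the $Q_i$ are smooth. By starting them with $Q=0$, we may suppose they have the same duration $T$. Let $\psi_i$ be the corresponding solutions with $\psi_i(0)=1$, and let $P_n=\sum n^2Q_i(n^2t,ny)1_{I_i}(y)$.

It suffices to treat smooth $f$ vanishing near the ends of the arcs. The function equal to $f(y)\psi_i(n^2t,ny)$ on $I_i$, and to $f(y)$ elsewhere, has residual $O(n)$ for a time $T/n^2$. Both claims now follow by averaging the periodic functions of $ny$.
\end{proof}

\begin{lemma} \lb{L5.4}
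For each $\veps$, there is a $K(\veps)$ so that every real $\Theta\in C(J)$ is realized within $\veps$ at cost at most $K(\veps)$.
\end{lemma}

\begin{proof}
We compress the wave before changing its phase. Identify $\bbT$ with $[-\f12,\f12]$, and let $\zeta\in C_0^\infty(-\f12,\f12)$ be a cutoff equal to $1$ on $[-\f14,\f14]$. Put $g_a=(2a)^{-1/2}\zeta(y)\sech(y/a)$. For $0\leq t<1$, let
\begin{gather*}
a(t)=a_0(1-t)^{2/3}\qquad\Lambda(t)=\int_0^ta^{-2}\,dt'\qquad Q=-2a^{-2}\sech^2(y/a)\\
\psi=g_a\exp\Bigl(is\Lambda+\f{i\dot ay^2}{4sa}\Bigr)
\end{gather*}
Apart from terms in which $\zeta$ is differentiated, the residual of $\psi$ is $-\ddot ay^2\psi/4sa$. Its norm is $O(\abs{\ddot a}a)=O(a_0^2(1-t)^{-2/3})$. The other terms are $O(a^{-2}e^{-1/4a})=O(a_0^2)$. Dropping the quadratic phase changes $\psi$ by $O(\abs{\dot a}a)=O(a_0^2)$. Also $\|Q\|_1\leq\int_0^14a^{-1}\,dt=12/a_0$. So for every $a_1\in(0,a_0)$, a control of cost at most $12/a_0$ takes $g_{a_0}$ to within $Ca_0^2$ of $e^{is\Lambda_1}g_{a_1}$, where $\Lambda_1\geq0$ depends on $a_1$.

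Fix $a_0$ small, depending only on $\veps$. Then $g_{a_0}$ is within $\veps$ of a smooth positive unit vector $g$, which is the ground state for the potential $g''/g$. By (iv), a fixed control takes $1$ to within $2\veps$ of $e^{is\Lambda_0}g_{a_0}$.

Pick $L=L(\veps)$ so that $g_{a_1}$ has norm at most $\veps$ outside $\abs{y}<La_1$. Apply Lemma~\ref{L5.3} on this arc, with a control that realizes $\Theta-2s\Lambda_0-2s\Lambda_1$ within $\veps$. By Lemma~\ref{L5.2}, the cost of that control is bounded independently of $a_1$. So for small $a_1$, this step costs at most $1$. Now reverse the first two steps by (iii). We have realized $\Theta$ within $C\veps$ at a cost independent of $\Theta$.
\end{proof}

\begin{lemma} \lb{L5.5}
For each $\veps$, there is a $K'(\veps)$ with the following property. Let $X,Y$ be finite unions of arcs. Let $f,g,h\in\calH$, where $f$ is supported in $J\times X$, $g$ is supported in $J\times Y$, and $\|f(s)\|=\|g(s)\|$ for a.e.\ $s$. Then some control of cost at most $K'(\veps)(\abs{X}+\abs{Y})$ obeys
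\[
\|U_Q(f+h)-(g+h)\|\leq\veps(\|f\|+\|h\|)+2\|1_{X\cup Y}h\|
\]
\end{lemma}

\begin{proof}
A measurable real $\Theta$ supported in $J\times X$ is a limit in measure of functions $\sum\Theta_i1_{I_i}$ with $\Theta_i$ continuous and $I_i\subset X$. So, by Lemmas~\ref{L5.3} and \ref{L5.4}, any $F\in\calH$ can be taken to within $3\veps\|F\|$ of $e^{i\Theta}F$ at cost at most $2K(\veps)\abs{X}$. We will change the phase on $X$, evolve freely for a short time $t$, and change the phase on $Y$.

We may suppose $h=0$ on $X\cup Y$, which accounts for the last term in the estimate. By approximation, we may suppose $\abs{f}$ and $\abs{g}$ are step functions of $(s,y)$. On each $s$-interval of constancy, cut their supports into intervals $X_i$ and $Y_i$ on which they are constant, with $\int_{X_i}\abs{f}^2=\int_{Y_i}\abs{g}^2$. Let $y\mapsto\alpha y+\beta$, with $\alpha>0$, map $X_i$ onto $Y_i$. Completing the square in the free kernel on $\bbR$ gives
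\[
\Bigl(e^{i\tau\partial^2}\bigl[Fe^{i((\alpha-1)y^2+2\beta y)/4\tau}\bigr]\Bigr)(\alpha y+\beta)=\alpha^{-1/2}e^{i\vartheta(y)}\bigl(e^{i(\tau/\alpha)\partial^2}F\bigr)(y)
\]
with $\vartheta$ real and independent of $F$. For $F\in C_0^\infty(X_i)$, the last factor tends to $F$ in the Schwartz space as $\tau\to0$. So we may periodize, and then pass to all $F\in L^2(X_i)$ by unitarity.

Give $f$ the displayed phase on each $X_i$, with $\tau=st$. As $t\to0$, the free evolution takes it to within $o(1)$ of a function of modulus $\abs{g}$, and changes $h$ by $o(1)$. A change of phase on $Y$ produces $g$. Renaming $\veps$ completes the proof.
\end{proof}

\begin{lemma} \lb{L5.6}
Let $\theta,\veps>0$, $m\geq1$, and $I=[y_0,y_0+\ell]$ with $\ell\leq\f14$. There are finite unions of arcs $X,Y\subset[y_0,y_0+2\ell]$ of measure $\ell/m$ and, for all large $N$, a control $Q$ of cost $2\theta\ell$ and vectors $G_-,G_+\in\calH$ supported in $J\times X$ and $J\times Y$, so that
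\begin{gather}
\|G_-(s)\|^2\leq\f{\ell}{(s_1\theta)^2}\qquad0\leq\|G_+(s)\|^2-\|G_-(s)\|^2\leq2\ell \lb{5.2}\\
\|U_Q(G_-+1_I)-G_+\|\leq\veps \lb{5.3}
\end{gather}
Moreover, if $h\in L^2(\bbT)$ vanishes on $I$, then $U_Q(s)h\to h$ as $N\to\infty$, uniformly in $s$.
\end{lemma}

\begin{proof}
Let $w=\ell/m^2$. For $\alpha=(i,j)$ with $0\leq i,j<m$, put
\[
c_\alpha=y_0+(i+jm+\tfrac12)w\qquad u_\alpha=u_0+(jm-i)w
\]
where $u_0$ is a large integer. The intervals of length $w$ centered at the $c_\alpha$ tile $I$. Modulo $1$, $c_\alpha-u_\alpha$ depends only on $i$ and $c_\alpha+u_\alpha$ only on $j$. Let $X$ and $Y$ be the unions of the arcs of length $w$ centered at these two sets of $m$ points.

Pick a nonzero smooth even $F$ with $0\leq F\leq1$, supported in $\abs{y}\leq(\f12-\eta)w$ for some $\eta>0$, so that $\|\sum F(\cdot-c_\alpha)-1_I\|<\veps/2$. Take $u_0\geq3$ so large that all ratios $u_\alpha/u_{\alpha'}$ are at most $1+\eta/2$.

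Fix $\alpha$ and drop it from the notation. Let $p=u/4s$, and let $q\in C_0^\infty(0,1)$ have $q\leq0$ and $\int q=-\theta u$. We seek a solution of $-\phi''+q\phi=p^2\phi$ with
\[
\phi(z)=A_-e^{ipz}\quad(z\leq0)\qquad\phi(z)=e^{-ipz}+A_+e^{ipz}\quad(z\geq1)
\]
For a $\delta$-function $q$, it exists and $\abs{A_-}=2p/\theta u=1/2s\theta$. So if $q$ has small enough support, it exists for all $s\in J$ with $\abs{A_-}^2\leq\f12(s_1\theta)^{-2}$. Constancy of the Wronskian gives $\abs{A_+}^2=\abs{A_-}^2+1$.

Use the time variable $\tau=Nt-1\in[-1,1]$, so \eqref{5.1} becomes $i\partial_\tau\psi=sN^{-1}(-\partial_y^2+Q)\psi$. Let $z=N(y-c-u\tau/2)$. Put $Q_\alpha=N^2q(z)$ for $\abs{\tau}\leq w/u$, and $Q_\alpha=0$ otherwise. Its cost is $2\theta w$. With $\zeta$ smooth, $0$ for $z\leq0$ and $1$ for $z\geq1$, let
\[
\psi_\alpha=F(y-c-u\tau)e^{ipz}\phi(z)+\zeta(z)[F(y-c)-F(y-c-u\tau)]
\]
Thus
\[
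\psi_\alpha=\begin{cases}A_-F(y-c-u\tau)e^{2ipz}&z\leq0\\F(y-c)+A_+F(y-c-u\tau)e^{2ipz}&z\geq1\end{cases}
\]
Since $u=4sp$, the residual is $O(1/N)$ in these two regions. The layer $0\leq z\leq1$ has width $1/N$. There, $e^{ipz}\phi(z)$ is an exact solution for the potential $N^2q(z)$, and the bracket is $O(1/N)$ because $F$ is even. So the residual is $O(1)$ in the layer. For $\abs{\tau}\geq w/u$, $\psi_\alpha$ vanishes in the layer, so switching off $Q_\alpha$ does not matter. In all, the residual is $O(N^{-1/2})$ in $L^2$.

Let $Q$ and $\psi$ be the periodizations of $\sum Q_\alpha$ and $\sum\psi_\alpha$. On the support of $Q_{\alpha'}$, both $\abs{y-c_{\alpha'}}$ and $\abs{y-c_{\alpha'}-u_\alpha\tau}$ are at most $\f12(1+\eta)w+O(1/N)$. The centers and their integer translates are at least $w$ apart. So, for large $N$, each $Q_\alpha$ meets only its own $\psi_\alpha$, and $\psi$ has residual $O(N^{-1/2})$.

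At $\tau=-1$, $\psi=G_-+\sum F(\cdot-c_\alpha)$, and at $\tau=1$, $\psi=G_+$. Here $G_\pm$ is the periodization of $\sum_\alpha A_\pm F(y-c\mp u)e^{2ipz}$. The frequencies $Nu_\alpha/2s$ are distinct, so $\|G_\pm(s)\|^2\to\sum_\alpha\abs{A_\pm}^2\|F\|^2$ uniformly in $s$. This gives \eqref{5.2} and \eqref{5.3}. Finally, a smooth $h$ vanishing near $I$ has residual $O(1/N)$, and the last assertion follows by density.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T5.1}]
It suffices to get cost and error at most $C\veps$, with $\veps<1$. Take $\theta=\veps$ and $\ell=1/L$, where $L\geq4$ is an integer so large that $\ell\leq\veps^2$ and $\ell\leq(s_1\theta)^2\veps^2$. Let $\veps_1=\veps/L$. Pick $m$ and $\kappa<\ell$ with
\[
(K'(\veps_1)+1)(\kappa+1/m)\leq\veps_1^2
\]
We pass through the states
\[
F_n=\sigma_n(s)b+1_{[n\ell,1-\ell]}\qquad n=1,\dots,L-1
\]
where $\sigma_1=\veps$ and $\veps^2\leq\sigma_n^2\leq\veps^2+2n\ell$. Note that $\|F_1-1\|\leq3\veps$.

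Given $F_n$ with $n\leq L-2$, apply Lemma~\ref{L5.6} to $I=[n\ell,(n+1)\ell]$ with accuracy $\veps_1$. Take $N$ so large that $b$ and $1_{[(n+1)\ell,1-\ell]}$ move by at most $\veps_1$. The sets $X$ and $Y$ do not meet $(0,\kappa)$. By \eqref{5.2}, we can define $\sigma,\sigma_{n+1}\geq0$ by
\[
\sigma^2=\sigma_n^2-\|G_-(s)\|^2\qquad\sigma_{n+1}^2=\sigma^2+\|G_+(s)\|^2
\]
Use Lemma~\ref{L5.5} to turn $\sigma_nb$ into $\sigma b+G_-$. Then apply the control of Lemma~\ref{L5.6}. Then use Lemma~\ref{L5.5} to turn $\sigma b+G_+$ into $\sigma_{n+1}b$. This takes $F_n$ to within $C\veps_1$ of $F_{n+1}$, at cost at most $2\theta\ell+C\veps_1$.

Altogether, $1$ is taken to within $C\veps$ of $\sigma_{L-1}b$ at cost $C\veps$. Since each $U_Q(s)$ is unitary, $\|\sigma_{L-1}-1\|_{L^2(J)}\leq C\veps$. A last use of Lemma~\ref{L5.5} turns $b$ into $e^{i\Theta}b$.
\end{proof}

\section{Generic Couplings Without Absolutely Continuous Spectrum} \lb{s6}

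It remains to prove Theorem~\ref{T1.4}. We will concentrate the outgoing wave by Theorem~\ref{T5.1}, reflect it from small mirrors, and then use Baire's theorem as in Simon \cite{Sim95}. Focusing was also the idea behind the counterexample of \cite{BY}. The main step is

\begin{proposition} \lb{P6.1}
Let $d\geq2$, let $W_0,f\in C_0^\infty(\bbR^d)$ be real, and let $\veps>0$ and $n\geq0$. There are a $W_1\in C_0^\infty(\bbR^d)$ with $W_1\leq0$ and an open $S\subset\bbR$ with $\abs{S}<\veps$ so that
\begin{gather}
\|W_1\|_{C^n}+\int\f{\abs{W_1(x)}}{(1+\abs{x})^{d-1}}\,dx<\veps \lb{6.1}\\
\|E_S(-\Delta+W_0+W_1)f\|^2>\|f\|^2-\veps \lb{6.2}
\end{gather}
where $E_S$ denotes the spectral projection.
\end{proposition}

The mirrors come from Pearson's sparse bump construction \cite{Pea}.

\begin{lemma} \lb{L6.2}
Let $I\subset(0,\infty)$ be a compact interval. Given $\veps$ and $n$, there are $\ell>0$, $q\in C_0^\infty(0,\ell)$ with $q\leq0$ and $\|q\|_{C^n}<\veps$, and a real step function $\vartheta$ on $I$, with the following property. The solution $v_k$ of $-v''+qv=k^2v$ that equals $\Ima(e^{i\vartheta(k)}e^{ikx})$ for $x\leq0$ equals $\Ima(\tau(k)e^{ikx})$ for $x\geq\ell$, where $\abs{\tau}\leq2$ and $\int_I\abs{\tau}^2\,dk<\veps^2$.
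\end{lemma}

\begin{proof}
Write real free solutions as $\Ima(ze^{ikx})$. Crossing a compactly supported $q$ acts by $T_q(k)z=\alpha z+\beta\bar z$, with $\abs{\alpha}^2-\abs{\beta}^2=1$. Fix one bump $q_0\leq0$ with $\|q_0\|_{C^n}<\veps$, of short support and small enough that $\beta\neq0$ on $I$ by the Born approximation. The mean of $\abs{\alpha+\beta e^{i\phi}}^{-2}$ over $\phi$ is $1$. So the mean of $\abs{\alpha+\beta e^{i\phi}}^{-1}$ is less than some $c<1$, uniformly on $I$.

Translating the bump by $x_0$ multiplies $\beta$ by $e^{-2ikx_0}$. By the Riemann--Lebesgue lemma, adding a copy far enough to the right multiplies $\int_I\abs{T_q(k)1}^{-1}\,dk$ by at most $c$. So we can make this integral as small as we like. Since $\det T_q=1$,
\[
\min_{\abs{z}=1}\abs{T_qz}^2=\|T_q\|^{-2}\leq\min(1,\abs{T_q1}^{-1})
\]
Choose a step function $\vartheta$ with $\abs{T_qe^{i\vartheta}}\leq2\|T_q\|^{-1}$.
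\end{proof}

\begin{lemma} \lb{L6.3}
Let $H$ be selfadjoint, let $E_m$ be finitely many reals at least $\Delta$ apart, and let $u_m\in D(H)$. For $0<\eta<\f12$, put $S=\bigcup_m(E_m-\eta\Delta,E_m+\eta\Delta)$. Then
\[
\sum_m\abs{\langle f,u_m\rangle}\leq\|E_S(H)f\|\Bigl(\sum_m\|u_m\|^2\Bigr)^{1/2}+\f{2\|f\|}{\eta\Delta}\Bigl(\sum_m\|(H-E_m)u_m\|^2\Bigr)^{1/2}
\]
\end{lemma}

\begin{proof}
If $P_m$ is the spectral projection for the $m$th interval, then
\[
\langle f,u_m\rangle=\langle P_mf,u_m\rangle+\langle(H-E_m)^{-1}(1-P_m)f,(H-E_m)u_m\rangle
\]
For each $x$, the sum of $\abs{x-E_m}^{-2}$ over those $m$ with $\abs{x-E_m}\geq\eta\Delta$ is at most $4(\eta\Delta)^{-2}$. Now use the Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P6.1}]
Let $H_0=-\Delta+W_0$. Multiplying by $r^{(d-1)/2}$, we work in $L^2(dr\,d\omega)$, where $-\Delta$ becomes $-\partial_r^2+r^{-2}(-\Delta_\omega+c_d)$.

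We recall standard facts about compactly supported potentials \cite{Yaf}. The set $\sigma(H_0)\cap(-\infty,0]$ is finite. For $k>0$ and large $r$,
\[
(H_0-k^2-i0)^{-1}f=e^{ikr}(a(k,\omega)+a'(k,r,\omega))
\]
where $a$ is continuous, and $a'$ and $\partial_ra'$ are $O(1/r)$, locally uniformly in $k$. The function $u_k=\Ima(H_0-k^2-i0)^{-1}f$ solves $H_0u_k=k^2u_k$, and $\langle f,u_k\rangle=k\|a(k)\|^2$. On $(0,\infty)$, the spectral measure of $f$ is $\f2\pi k^2\|a(k)\|^2\,dk$.

Choose $I=[k_1,k_2]\subset(0,\infty)$ so that $M=\f2\pi\int_Ik^2\|a\|^2\,dk$ is within $\veps/3$ of the total mass on $(0,\infty)$. Let $\veps_1$ be small. Below, $C$ is independent of $\veps_1$, while $O(\cdot)$ and $o(\cdot)$ refer to $R\to\infty$ with everything else fixed, uniformly in $k\in I$.

\smallskip
\emph{The potential.} Let $\theta=\arccos\omega_d$. Away from the two poles, $\theta$ is smooth and $\abs{\nabla_\omega\theta}=1$. Approximate $a$ in $L^2(d\omega)$, within $\veps_1$ for every $k\in I$, by a finite sum $\tilde a=\sum_ia_i(k)Y_i(\omega)$. Here the $a_i$ are step functions, and the $Y_i$ are smooth real unit vectors with disjoint supports avoiding the poles. Let $\eta_i$ be smooth cutoffs equal to $1$ on $\supp Y_i$, also with disjoint supports avoiding the poles.

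Take $q,\vartheta,\tau,v_k$ from Lemma~\ref{L6.2} with accuracy $\veps_1$. Let $s=1/2k$. By Theorem~\ref{T5.1}, there are a real unit vector $b\in C_0^\infty(0,\kappa)$, with $\kappa\|q\|_1\leq\veps_1$, and controls $Q_i\in C_0^\infty((0,T)\times\bbT)$ of cost at most $\veps_1$, so that the following holds. If $\psi_i(k,t,y)$ solves \eqref{5.1} for $Q_i$ and all real $t$, with
\[
\psi_i(k,T,\cdot)=\abs{a_i(k)}e^{i\vartheta(k)}b
\]
then $e_i(k)=\|\psi_i(k,0,\cdot)-a_i(k)\|$ obeys $\sum_i\int_Ie_i^2\,dk\leq\veps_1^2$. Note that $\|\psi_i(k,t,\cdot)-a_i(k)\|=e_i(k)$ for all $t\leq0$. Put
\[
e(k)=\veps_1+\Bigl(\sum_ie_i(k)^2\Bigr)^{1/2}+\abs{\tau(k)}
\]
This function is piecewise continuous, $e\leq C$, and $\int_Ie^2\,dk\leq C\veps_1^2$.

Let $\chi$ be a smooth cutoff on $\bbT$ equal to $1$ on $\supp b$, with $\int\chi\leq\kappa$. For large $R$, put
\[
N^2=6TR\qquad t(r)=N^2\Bigl(\f1{2R}-\f1r\Bigr)
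\]
so $t(2R)=0$ and $t(3R)=T$. Define
\begin{equation} \lb{6.3}
W_1(r\omega)=\sum_i\eta_i(\omega)\Bigl[\f{N^2}{r^2}\,Q_i(t(r),N\theta)+q(r-3R)\chi(N\theta)\Bigr]
\end{equation}
Since $N/R\to0$, we have $\|W_1\|_{C^n}\leq C\veps_1+o(1)$. Since $dt=N^2r^{-2}dr$, averaging the periodic functions of $N\theta$ gives $\iint\abs{W_1}\,dr\,d\omega\leq C\veps_1+o(1)$. So \eqref{6.1} holds if $\veps_1$ is small and $R$ is large. Let $H=H_0+W_1$.

\smallskip
\emph{The quasimodes.} For $R\leq r\leq4R$, let $\Psi=\sum_iY_i(\omega)\psi_i(k,t(r),N\theta)$. Off the shell $3R\leq r\leq3R+\ell$,
\begin{equation} \lb{6.4}
\begin{split}
(H-k^2)e^{ikr}\Psi&=e^{ikr}\f{N^2}{r^2}\sum_iY_i\,(-2ik\partial_t-\partial_y^2+Q_i)\psi_i+O(N/R^2)\\
&=O(R^{-3/2})
\end{split}
\end{equation}
by \eqref{5.1}. Also $\partial_r\Psi=O(1/R)$. In $L^2(d\omega)$, we have $\|\Psi(r)\|=\|\tilde a\|+o(1)$, and $\|\Psi(r)-a\|\leq e(k)+o(1)$ for $r\leq2R$. At $r=3R$, $\Psi=e^{i\vartheta}\Phi$, where $\Phi=\sum\abs{a_i}Y_i\,b(N\theta)$ is real.

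Let $k=k_m=m\pi/3R\in I$, so $e^{3ikR}=(-1)^m$. Let $\zeta$ be a smooth cutoff, $0$ on $(-\infty,\f14]$ and $1$ on $[\f34,\infty)$. Define
\[
U_k=\begin{cases}
(1-\zeta(\tfrac rR-1))u_k+\zeta(\tfrac rR-1)\Ima(e^{ikr}\Psi)&r\leq3R-1\\
(-1)^mv_k(r-3R)\Phi&3R\leq r\leq3R+\ell\\
(1-\zeta(\tfrac rR-3))\Ima(e^{ikr}\tau e^{-i\vartheta}\Psi)&r\geq3R+\ell+1
\end{cases}
\]
On each of the two omitted unit intervals, the adjacent expressions and their $r$-derivatives differ by $O(1/R)$, and we interpolate using $\zeta$. Then $U_k\in D(H)$.

Since $N^2/R^2=O(1/R)$ and $\chi b=b$, we have $(H-k^2)U_k=O(1/R)$ for $3R-1\leq r\leq3R+\ell+1$. Elsewhere, the only errors besides \eqref{6.4} come from the two slow cutoffs. Their derivatives are at most $C/R$, on intervals of length $R$. They multiply functions which, with their $r$-derivatives, have $L^2(d\omega)$ norm at most $Ce(k)+o(1)$. Hence
\begin{equation} \lb{6.5}
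\|(H-k^2)U_k\|^2\leq CR^{-1}(e(k)^2+o(1))
\end{equation}
For $1\ll r\leq3R-1$, $U_k$ is the imaginary part of $e^{ikr}$ times a slowly varying amplitude of norm at most $\|a\|+\veps_1+o(1)$. The part beyond the mirror has squared norm at most $CR\abs{\tau}^2+o(R)$. So
\begin{equation} \lb{6.6}
\|U_k\|^2\leq\tfrac32R\,(\|a(k)\|^2+Ce(k)+o(1))
\end{equation}

\smallskip
\emph{The spectral measure.} Apply Lemma~\ref{L6.3} with
\[
E_m=k_m^2\qquad\Delta=\f{2\pi k_1}{3R}\qquad u_m=\f{2k_m}{3R}\,U_{k_m}
\]
Call the resulting set $S_1$. Then $\abs{S_1}\leq4\eta k_1\abs{I}+o(1)$, and we fix $\eta$, independently of $\veps_1$, so that this is less than $\veps/2$. The sums over $m$ are Riemann sums. Since $\langle f,U_k\rangle=k\|a(k)\|^2$, \eqref{6.5} and \eqref{6.6} give
\[
M\leq(M+C\veps_1)^{1/2}\liminf_{R\to\infty}\|E_{S_1}(H)f\|+C\veps_1/\eta
\]
So $\|E_{S_1}(H)f\|^2>M-\veps/3$ for small $\veps_1$ and large $R$.

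Finally, let $S_0\subset(-\infty,k_1^2/2)$ be an open neighborhood of $\sigma(H_0)\cap(-\infty,0]$ with $\abs{S_0}<\veps/2$. As $R\to\infty$, $H\to H_0$ in the strong resolvent sense, so
\[
\liminf_{R\to\infty}\|E_{S_0}(H)f\|^2\geq\|E_{(-\infty,0]}(H_0)f\|^2
\]
Thus $S=S_0\cup S_1$ obeys \eqref{6.2}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1.4}]
Let $\mathcal X$ be the set of smooth $W\leq0$ that obey \eqref{1.1} and tend to zero with all their derivatives. With the $C^n$ norms and the norm in \eqref{1.1}, it is a complete metric space, and its compactly supported elements are dense. Let $\{f_j\}$ be a total sequence of real functions in $C_0^\infty(\bbR^d)$.

Let $\mathcal O_{jn}$ be the set of $W\in\mathcal X$ for which there is an open $S$ with $\abs{S}<1/n$ and $\|E_S(-\Delta+W)f_j\|^2>\|f_j\|^2-1/n$. It is open because spectral measures depend weakly continuously on $W$, and it is dense by Proposition~\ref{P6.1}. So $\mathcal G=\bigcap_{j,n}\mathcal O_{jn}$ is a dense $G_\delta$. For $W\in\mathcal G$, each $f_j$ has a singular spectral measure, so $-\Delta+W$ has no absolutely continuous spectrum.

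Multiplication by $\lambda>0$ is a homeomorphism of $\mathcal X$. By Baire's theorem, there is a $W$ with $\lambda W\in\mathcal G$ for all rational $\lambda>0$. Then $\{\lambda>0:\lambda W\in\mathcal G\}$ is a dense $G_\delta$, which proves (b). Part (a) follows from Theorem~\ref{T1.2}, since the essential spectrum is $[0,\infty)$.
\end{proof}

\end{document}
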